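\documentclass[11pt]{amsart}
\usepackage{palatino,amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\OO{\mathcal{O}}
\def\mm{\overline{\mathcal{M}}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\DD{\mathfrak{D}}
\def\Sym{\operatorname{Sym}}
\def\Res{\operatorname{Res}}
\def\vir{\mathrm{vir}}

\begin{document}
\title{On the slope of non-abelian Brill-Noether divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The slope $s(\mm_g)$ of the moduli space of stable complex curves of genus $g$ is the infimum of the numbers $s$ for which $s\lambda-\delta_0-\cdots-\delta_{\lfloor g/2\rfloor}$ is effective. Harris, Mumford and Eisenbud \cite{HM}, \cite{EH} proved that $\mm_g$ is of general type for $g\geq 24$ by bounding this invariant, chiefly by means of the Brill-Noether divisors, which have slope $6+\frac{12}{g+1}$. Harris and Morrison \cite{HMo} conjectured that no smaller slope occurs. The counterexamples found in \cite{FP}, \cite{F1}, \cite{FJP} and \cite{F2} all have slope greater than $6$, and whether $s(\mm_g)\geq 6$ for every $g$ was long an open question, see \cite{CFM}. Bakker and Grushevsky \cite{BG} have recently shown that $s(\mm_g)$ has order $(\log g)^{-2}$, so the answer is negative once $g$ is sufficiently large. Their argument is asymptotic, and is modelled on Tai's existence proof for Siegel cusp forms. It remains to find geometrically defined divisors of slope below $6$, and to decide whether such slopes occur in moderate genus. We do both.

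\begin{theorem}\label{main}
One has $s(\mm_g)<6$ for every $g\geq 120$.
\end{theorem}

In particular, for $g\geq 120$ every non-isotrivial family of stable curves over a complete curve, having a general curve of genus $g$ among its fibres, satisfies $\deg\delta<6\deg\lambda$.

The divisors come from rank two vector bundles. For a curve $C$ of genus $g$, let $B_k(C)$ be the locus of semistable rank two bundles $E$ with $\det E\cong\omega_C$ and $h^0(E)\geq k$, introduced by Bertram and Feinberg \cite{BF} and by Mukai \cite{Mu}. Throughout the paper we define $k$, $n$ and $r$ by
\begin{equation}\label{knr}
n=\binom{k+1}{2},\qquad 3g-2=n+r,\qquad 0\leq r\leq k.
\end{equation}
Then $B_k(C)$ has expected dimension $r-1$. When $r=0$, the curves with $B_k(C)\neq\emptyset$ form the \emph{non-abelian Brill-Noether divisor}. When $r>0$, one obtains a divisor class by pushing forward the $r$-th power of the relative canonical class of the family of the varieties $B_k(C)$. In either case this gives a class
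$$\DD_g=a_g\lambda-b_g\delta_0$$
on the moduli space of irreducible curves with at most one node, see Definition \ref{defD}.

\begin{theorem}\label{slopes}
For $g\geq 120$ the class $\DD_g$ is pseudo-effective. If $r=0$, it is represented by an effective divisor supported on the non-abelian Brill-Noether locus. Furthermore, $b_g>0$ and
$$\frac{a_g}{b_g}<5.98,\qquad\qquad \frac{a_g}{b_g}=\frac{24\pi^2}{4\pi^2+3}+O\Bigl(\frac1g\Bigr).$$
\end{theorem}

The limit equals $5.576\ldots$, whereas the slopes of the classical Brill-Noether divisors tend to $6$. The first genus in our range with $r=0$ is $g=136$, where $k=28$. For very large $g$ the bound of \cite{BG} is of course stronger than ours. The number $120$ results from rather crude estimates and we do not expect it to be optimal.

\vskip 3pt

The classes $\DD_g$ have been studied in a few small genera. For $g=10$ one obtains the $K3$ divisor of \cite{FP}, and genus $13$ is the subject of \cite{FJP}. Farkas \cite{F2} computed them for $g=16,19,20$ and $21$, and deduced that $\mm_{19}$ and $\mm_{20}$ are of general type. The definition for $r>1$ and the use of Viehweg's positivity theorem are due to him.

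Three further steps are needed to treat all large genera. In Section 1 we show that singular sheaves can be ignored, and that components of excess dimension contribute effectively. In Section 2 we prove a positivity property of the Schur function of a staircase partition. In Section 3 we express $\DD_g$ in terms of this function by a closed formula, using Thaddeus's intersection numbers \cite{Th} on the Hecke graph, as was done for a fixed curve in \cite{Mu} and \cite{LNP}. Positivity then allows us, in Section 4, to estimate the formula without evaluating it.

\section{Brill-Noether classes in rank two}

We assume from now on that $g\geq 120$ and set $h:=g-1$. From (\ref{knr}) we have $\sqrt{6h}-\frac32<k<\sqrt{6g}$, and
\begin{equation}\label{kbig}
k\geq 26,\qquad k>1+2\sqrt{g+4}.
\end{equation}
Chow groups have rational coefficients. We rely on Teixidor's theorem \cite{Te}: on a general curve, the \emph{Petri map} $\Sym^2H^0(E)\to H^0(\Sym^2E)$ is injective for every semistable rank two bundle $E$ with canonical determinant.

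\subsection{Two test curves.}
Let $\cU$ be the stack of integral curves of arithmetic genus $g$ which are smooth, or have one node or one ordinary cusp. It is a smooth Deligne-Mumford stack \cite{Sch}, and $CH^1(\cU)$ has basis $\lambda$ and $\delta:=\delta_0$. We set $\kappa:=12\lambda-\delta$.

Fix a general curve $Y$ of genus $h$. For an effective divisor $Z$ of degree $2$ on $Y$, let $\nu\colon Y\to X_Z$ be the map contracting $Z$ to a point. The sections of $\omega_{X_Z}$ are those of $\omega_Y(Z)$ with total residue zero along $Z$. Fixing $q\in Y$, we obtain two families in $\cU$ parametrized by $Y$:
$$T_0:=\{X_{q+y}\}_{y\in Y},\qquad T_1:=\{X_{2y}\}_{y\in Y}.$$
We regard $Z$ as a divisor on $T_i\times Y$. Then $\lambda=\frac12Z(Z+K_Y)$ and $\kappa=(K_Y+Z)^2$, so
\begin{equation}\label{test}
(Z^2,\lambda,\kappa)=(4-2h,\ 1,\ 2h)\ \mbox{ on } T_0,\qquad (Z^2,\lambda,\kappa)=(8-8h,\ 2-2h,\ 0)\ \mbox{ on } T_1.
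\end{equation}
A divisor class on $\cU$ is thus determined by its degrees on $T_0$ and $T_1$. Since $\cU$ has no non-constant regular functions, \emph{a closed subset of $\cU$ disjoint from $T_0\cup T_1$ has codimension at least two}.

\begin{lemma}\label{gap}
Let $F$ be a rank two bundle on $Y$ with $\chi(F)\in\{0,2\}$ and $h^0(F)\geq k$. Then $F$ has no line subbundle $A$ with $|\chi(A)|\leq 2$.
\end{lemma}

\begin{proof}
By the Brill-Noether theorem, a line bundle $L$ on $Y$ satisfies $h^0(L)h^1(L)\leq h$. If $|\chi(L)|\leq4$, this gives $h^0(L)\leq\frac12\chi(L)+\sqrt{h+4}$. Applying this to $A$ and $F/A$ contradicts (\ref{kbig}).
\end{proof}

Together with Teixidor's theorem, this shows that each $F\in B_k(Y)$ is stable with $h^0(F)=k$, and that $B_k(Y)$ is empty or smooth of dimension $r-4$. The same holds on a general curve of genus $g$, with dimension $r-1$. Sets of negative dimension are understood to be empty.

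\begin{lemma}\label{boundary}
Let $X=X_Z$ for an arbitrary $Z$.

(i) Let $E$ be a semistable torsion-free sheaf of rank two on $X$ with $\chi(E)=0$ and $h^0(E)\geq k$, carrying a non-zero skew form with values in $\omega_X$. Then $E$ is stable and the form is non-degenerate.

(ii) The sheaves in (i) which are not locally free, or have $h^0(E)>k$, depend on at most $r-2$ parameters.

(iii) If $A$ is torsion-free of rank one on $X$ and $\chi(A)<0$, then no non-zero element of $\Sym^2H^0(A)$ vanishes at the generic point of $X$.
\end{lemma}

\begin{proof}
(i) A rank one sheaf on $X$ with $\chi=0$ embeds in the direct image of a line bundle on $Y$ with $\chi=1$. The estimate in Lemma \ref{gap} then shows that $E$ is not strictly semistable. A non-zero map between the stable sheaves $E$ and $\mathcal{H}om(E,\omega_X)$ is an isomorphism.

(ii) Let $(\OO,\mathfrak m)$ be the local ring of the singular point and $\widetilde\OO$ its normalization. Locally $E$ is a sum of copies of $\OO$ and $\widetilde\OO$. A skew form on $\OO\oplus\widetilde\OO$ takes values in $\mathfrak m\omega_X$, hence is degenerate. So if $E$ is not locally free, then $E=\nu_*F$ with $F\in B_k(Y)$, and there are at most $r-4$ parameters.

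Suppose $E$ is locally free with $h^0(E)>k$. For a local basis $e_1,e_2$, let $F$ agree with $E$ away from the singular point and with $\widetilde\OO e_1\oplus\mathfrak me_2$ at it. This is a bundle on $Y$ with determinant $\omega_Y$, depending on the line spanned by $e_1$ in the fibre of $E$. The sheaf $E':=E\cap F$ has colength one in both $E$ and $F$. Hence $F$ is semistable and lies in $B_k(Y)$, so $h^0(F)=k$. Given $F$, the sheaf $E'$ is specified by a hyperplane in the $4$-dimensional space $F_{|Z}$. It determines $E+F=\mathcal{H}om(E',\omega_X)$, which has at most $k+1$ sections. Therefore it also determines $E$, which is generated by $E'$ and $H^0(E+F)$. So the pairs consisting of $E$ and a line depend on at most $(r-4)+3$ parameters.

(iii) The sections of $A$ generate a line bundle on $Y$ of degree at most $h-1$, which we enlarge to a line bundle $L$ of degree $h-1$. Now apply Teixidor's theorem to $L\oplus\omega_YL^{-1}$.
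\end{proof}

\subsection{The virtual class.}
Let $\sigma\colon\mathcal P\to\cU$ be Simpson's relative moduli space \cite{Si} of semistable rank two sheaves with $\chi=0$. We write $\cE$ for a family of sheaves and $\wp$ for the projection along the curve. The map $\sigma$ is projective, and the class
$$H:=-\tfrac12c_1(R\wp_*\cE)$$
is relatively ample. Let $\cN\subseteq\mathcal P$ be the space of stable vector bundles with canonical determinant, which is smooth over $\cU$ of relative dimension $3g-3$. A universal bundle with $\det\cE=\omega_\wp$ exists on a $\mu_2$-gerbe over $\cN$, and all Chern classes refer to this normalization.

Let $\cB^\circ\subseteq\cN$ be the locus where $h^0=k$, let $\cB$ be its closure in $\mathcal P$, and let $W:=\wp_*\cE$ on $\cB^\circ$. Locally $\cB^\circ$ is the zero scheme of a symmetric $k\times k$ matrix, whose derivative along the fibres of $\cN$ is dual to the Petri map \cite{BF}, \cite{Mu}. Its normal cone therefore embeds in $\Sym^2W^\vee$. Intersecting the cone with the zero section gives a class $[\cB^\circ]^{\vir}$ of relative dimension $r-1$, which is compatible with base change \cite[Proposition 7.2]{BeF}.

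Let $U\subseteq\cU$ consist of the curves which satisfy the conclusion of Lemma \ref{boundary} (iii), over which all points of $\cB$ are stable, and over which $\cB\setminus\cB^\circ$ has dimension at most $r-2$. These conditions are open, the first by properness of the compactified Jacobian. A skew form on the generic fibre of a family over a discrete valuation ring can be rescaled to have non-zero reduction. Hence Lemma \ref{boundary} applies to all points of $\cB$ over $T_0\cup T_1$. It follows that $U$ contains both test curves, and $CH^1(U)=CH^1(\cU)$.

From now on we work over $U$. For dimension reasons $[\cB^\circ]^{\vir}$ extends \emph{uniquely} to a class $[\cB]^{\vir}$ on $\cB$, and the same is true after base change to $T_0$ or $T_1$.

\begin{definition}\label{defD}
We set $\xi:=H+\frac{7\lambda-\delta}{k-7}$ and $\DD_g:=\sigma_*\bigl(\xi^r\cap[\cB]^{\vir}\bigr)\in CH^1(U)$.
\end{definition}

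\subsection{Effectivity.}
A class on $U$ is called pseudo-effective if it is a limit of effective classes.

\begin{proposition}\label{psef}
The class $\DD_g$ is pseudo-effective. If $r=0$, it is represented by an effective divisor supported on $\sigma(\cB)$.
\end{proposition}

\begin{proof}
We are free to remove subsets of codimension two from $U$, in particular the curves with automorphisms. Let $\cS\subseteq\cB$ be the closure of the generic fibre, which is empty if $r=0$. By Teixidor's theorem, $[\cB]^{\vir}$ is the sum of $[\cS]$ and of the contributions of those components of the normal cone which do not dominate $U$.

\vskip 3pt
\noindent{\bf (i)} For $\cS$ we follow \cite{F2}. Grothendieck-Riemann-Roch gives $\wp_*c_2(\cE)=2\lambda+2H$ and
$$K_{\cN/U}=3\lambda+\kappa-4\wp_*c_2(\cE)=7\lambda-\delta-8H.$$
As $c_1(W^\vee)=H$, we have $K_{\cN/U}+c_1(\Sym^2W^\vee)=(k-7)\xi$. The Koszul complex of the $n$ local equations of $\cB^\circ$ maps to a free resolution of $\OO_\cS$. Dualizing, we obtain on $\cS\cap\cB^\circ$ a morphism
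$$\omega_\cS=\mathcal{E}xt^n(\OO_\cS,\omega_\cN)\longrightarrow\omega_\cN\otimes\det\Sym^2W^\vee_{|\cS},$$
which on the generic fibre is the adjunction isomorphism. We may assume $\cS$ is flat over $U$, so that $\cS\setminus\cB^\circ$ has codimension at least two in $\cS$. Composing with the trace map of the normalization $\cS'$, we find that $(k-7)\xi-K_{\cS'/U}$ is effective and vertical.

Let $\widetilde\cS$ be a resolution of $\cS'$. For divisible $m$, the sheaf $\sigma_*\omega^m_{\widetilde\cS/U}$ is then a subsheaf of full rank of $\sigma_*\OO_{\cS'}(m(k-7)\xi)$. By Viehweg's theorem \cite{V}, direct images of relative pluricanonical sheaves under a surjective map of smooth projective varieties are weakly positive, so their determinants are pseudo-effective. We apply this to a compactification of $\widetilde\cS\to U$. It follows that
$$c_1\bigl(\sigma_*\OO_{\cS'}(m(k-7)\xi)\bigr)=\frac{m^r(k-7)^r}{r!}\,\sigma_*(\xi^r\cap[\cS])+O(m^{r-1})$$
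is pseudo-effective, and so is $\sigma_*(\xi^r\cap[\cS])$.

\vskip 3pt
\noindent{\bf (ii)} Let $\mathfrak C$ be a component of the normal cone whose support dominates a divisor in $U$. It contributes a multiple of this divisor to $\DD_g$, and we show that the multiple is non-negative.

Choose an alteration $\Sigma$ of the closure of the support in $\cB$, carrying a family $\cE$ with a non-degenerate skew form valued in $\omega_\wp$. Near the generic point of the divisor, choose a relative Cartier divisor $\Delta$ of large degree on the universal curve. After blowing up $\Sigma$, the kernel of the Petri map at its generic point extends to a subbundle $\cK$ of $\Sym^2\wp_*\cE(\Delta)$. By continuity, each fibre of $\cK$ consists of tensors $Q\in\Sym^2H^0(E)$ with $Q(x,x)=0$ for all smooth points $x$.

The normal cone is invariant under translation by the image of the tangent bundle of $\cN$, see \cite[Lemma 3.2]{BeF}. So the strict transform of $\mathfrak C$ is the preimage of a cone in $\cK^\vee$. Up to a positive factor, the contribution of $\mathfrak C$ is the push-forward of the intersection of that cone with the zero section. This holds over $\cB^\circ$, hence over $\cB$ by uniqueness of the extension. A cone in a nef vector bundle meets the zero section in a class having non-negative degree against powers of an ample divisor \cite[\S 8.2]{L}. It is thus enough to prove that $\cK^\vee$ is nef on the fibres of $\Sigma\to U$.

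Suppose a smooth complete curve $\Gamma$ maps to the fibre over $[X]$, and that $\cK_{|\Gamma}$ has a line subbundle $\mathcal L$ of positive degree. For a smooth point $x\in X$, the bundle $\cE_x$ on $\Gamma$ has degree zero. For general $x,y$, evaluation gives a non-zero map $\mathcal L\to\cE_x\otimes\cE_y$. Hence $\cE_x$ is unstable for general $x$, and the destabilizing line bundles $\mathcal A_x$ form a rank one subsheaf of $\cE$ on $X\times\Gamma$. The quotient of $\cE_x\otimes\cE_y$ by $\mathcal A_x\otimes\mathcal A_y$ is filtered by line bundles of non-positive degree, so $\mathcal L$ maps to $\mathcal A_x\otimes\mathcal A_y$. At a general point of $\Gamma$ we obtain a saturated rank one subsheaf $A\subseteq E$ and a non-zero $Q\in\Sym^2H^0(A)$ with $Q(x,x)=0$. Since $E$ is stable, $\chi(A)<0$. This contradicts the definition of $U$.
\end{proof}

\section{The staircase Schur function}

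The Schur function $\tau_k$ of the partition $(k,k-1,\ldots,1)$ is a polynomial of degree $n$ in the odd power sums $p_1,p_3,\ldots$, where $\deg p_j=j$. The coefficient of $p_1^n$ in it is $1/\eta_k$, where $\eta_k:=\prod_{j\leq k}(2j-1)!!$. We set
$$N:=3g-2,\qquad\Phi:=\eta_k\,p_1^r\,\tau_k,$$
so $\Phi$ has degree $N$. For $\Psi\in\mathbb Q[p_1,p_3,\ldots]$, we denote by $\Psi(d,\theta)$ its value at $p_j=d+j\theta$. We also introduce the derivations
$$D_i:=\sum_{j\ \mathrm{odd}}j(j-1)\cdots(j-i+1)\frac{\partial}{\partial p_j}.$$
After specialization $D_1$ becomes $\partial_\theta$, and the Euler operator $\mathsf E:=\sum jp_j\,\partial/\partial p_j$ becomes $(d+\theta)D_1+\theta D_2$.

\begin{proposition}\label{ward}
The following identities hold at $p_j=d+j\theta$:
\begin{align*}
\theta D_2\Phi&=N\Phi-(d+\theta)\partial_\theta\Phi,\\
\theta D_3\Phi&=-2\eta_k(d+\theta)^r\partial_\theta^2\tau_k-(2d+\theta)D_2\Phi,\\
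\theta D_2^2\Phi&=(N-2)D_2\Phi-D_3\Phi-(d+\theta)\partial_\theta D_2\Phi.
\end{align*}
\end{proposition}

\begin{proof}
The first and third follow from $\mathsf E\Phi=N\Phi$ and $[\mathsf E,D_2]=-2D_2-D_3$. For the second, write $\partial_j:=j\,\partial/\partial p_j$ and $D(z):=\sum_{j\ \mathrm{odd}}z^{j-1}\partial_j$. The Virasoro operator $\sum_jp_j\partial_{j+m}+\frac12\sum_{a+b=m}\partial_a\partial_b$ acts on Schur functions by removing border strips of length $m$, with certain weights. A staircase has no border strip of even length. Summing over even $m>0$ gives
$$D_1^2\tau_k+2\,(d+\theta\partial_z)\Bigl(z\,\frac{D(z)-D(1)}{z^2-1}\tau_k\Bigr)\Big|_{z=1}=0,$$
that is, $\bigl(D_1^2+dD_2+\frac\theta2(D_2+D_3)\bigr)\tau_k=0$. Finally, $D_2p_1=D_3p_1=0$.
\end{proof}

Up to normalization, the $\tau_k(d,\theta)$ are the Umemura polynomials of the fifth Painlev\'e equation \cite{NY}. The next formula is modelled on one for the sixth equation, conjectured by Noumi, Okada, Okamoto and Umemura and proved by Taneda and Kirillov, see \cite{KT}. Lacking a reference for the version we need, we include a proof. Set
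$$c_j(d):=(d-j+1)(d-j+3)\cdots(d+j-1).$$
For $J\subseteq\{1,\ldots,k\}$, let $J^c$ be its complement and $|J|$ the \emph{sum} of its elements.

\begin{proposition}\label{subsets}
One has
$$\eta_k\tau_k(d,\theta)=\sum_{J\subseteq\{1,\ldots,k\}}\theta^{\,n-|J|}\prod_{j\in J}c_j(d)\prod_{j\in J,\ i\in J^c}\frac{i+j}{|i-j|}.$$
\end{proposition}

\begin{proof}
In this proof $k\geq1$ is arbitrary. We use the description of the $\tau_k$ as tau functions of the KdV hierarchy, see \cite{AM} and \cite{D}. Let $\mathsf h_i$ be the complete symmetric functions, with the even power sums set to zero. Then $\tau_k$ is the Wronskian of $\mathsf h_1,\mathsf h_3,\ldots,\mathsf h_{2k-1}$ with respect to $p_1$. The associated dressing operator takes $\mathsf h_{2k+1}$ to $R:=\tau_{k+1}/\tau_k$ and $\pm1$ to $S:=\tau_{k-1}/\tau_k$. So, if $L$ is the Lax operator, both $R$ and $S$ solve $L^2\phi=0$ and $\partial_j\phi=(L^j)_+\phi$.

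Put $\rho:=\partial_1\log\tau_k$. For $j\geq3$, the operator $(L^j)_+$ acts on $\ker L^2$ as a first order operator with leading coefficient $\operatorname{res}L^{j-2}=\partial_{j-2}\rho$. The Wronskian $S\partial_1R-R\partial_1S$ is independent of $p_1$, and equals $1$ as one sees by letting $p_1\to\infty$. Therefore
$$S\,D(z)R-R\,D(z)S=1+z^2D(z)\rho.$$
We use this identity and its $z$-derivative at $z=1$, along with $\mathsf ER=(k+1)R$, $\mathsf ES=-kS$ and $\mathsf E\rho=-\rho$. At $p_j=d+j\theta$ they give
$$G:=SR_\theta-RS_\theta=1+\rho_\theta,\qquad(2k+1)RS=d+\theta-\rho+2\theta\rho_\theta.$$
Hence $(2k+1)(RS)_\theta=G+2\theta G_\theta$. Writing a dot for $\theta\partial_\theta$, this says that
$$\frac{\ddot R-(k+1)\dot R}{R}=\frac{\ddot S+k\dot S}{S}.$$
Set $\hat\tau_j:=\theta^{-j(j+1)/4}\tau_j$. Then $\hat\tau_{k+1}/\hat\tau_k$ and $\hat\tau_{k-1}/\hat\tau_k$ solve equations $\ddot\phi=(P+e^2/4)\phi$ with the same potential $P$, for $e=k+1$ and $e=k$ respectively.

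Let $d$ be general and put $\psi_j:=\theta^{j/2}+(-1)^{j-1}c_j(d)\theta^{-j/2}$. We claim that $\hat\tau_k$ is proportional to the Wronskian $\mathrm{Wr}(\psi_1,\ldots,\psi_k)$ with respect to $\log\theta$. This is clear for $k\leq1$. Assume it for $k-1$ and $k$. Then $P$ is the Darboux-Crum transform of the zero potential by $\psi_1,\ldots,\psi_k$. By Crum's theorem, $\hat\tau_{k+1}=\mathrm{Wr}(\psi_1,\ldots,\psi_k,\psi)$ for a linear combination $\psi$ of $\theta^{\pm(k+1)/2}$. The polynomial $\eta_{k+1}\tau_{k+1}$ is monic in $\theta$, and by the hook-content formula its constant term is $c_1\cdots c_{k+1}$. This forces $\psi$ to be proportional to $\psi_{k+1}$ and proves the claim. Expanding the Wronskian into Vandermonde determinants gives the formula.
\end{proof}

The point of this formula is that $C_j(x):=\mathrm i^{-j}c_j(\mathrm ix)$ has non-negative coefficients. Indeed, $C_0=1$, $C_1=x$ and $C_{j+1}=(x^2+j^2)C_{j-1}$. Define polynomials $\Gamma_m$ by
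\begin{equation}\label{Gamma}
\Phi(\mathrm ix,\theta)=\sum_{m=0}^N\binom Nm\,\mathrm i^m\,\Gamma_m(x)\,\theta^{N-m}.
\end{equation}

\begin{lemma}\label{positive}
(i) Each $\Gamma_m$ is a convex combination of polynomials $x^{m-|J|}\prod_{j\in J}C_j(x)$ with $|J|\leq m$.

(ii) For $x>0$ one has $x\,\Gamma_m\leq\Gamma_{m+1}\leq(x+k^2/x)\,\Gamma_m$.

(iii) One has $\Gamma_m(k/10)\leq(0.431k)^m$.

(iv) For $d\in\{0,\pm1\}$, both $\Phi(d,\theta)$ and $D_2\Phi(d,\theta)$ are divisible by $\theta^{g+1}$.
\end{lemma}

\begin{proof}
View $J$ as a strict partition. By Schur's formula, its shifted diagram has
$$|J|!\prod_{j\in J}\frac1{j!}\prod_{i<j\ \mathrm{in}\ J}\frac{j-i}{j+i}$$
standard tableaux. Its complement in the shifted staircase is a reflected copy of the diagram of $J^c$. Thus the last product in Proposition \ref{subsets} equals $\binom n{|J|}$ times the probability that the first $|J|$ entries of a random standard tableau of the shifted staircase fill $J$.

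Shuffle such a tableau at random with $r$ further boxes, and let $J_m$ be the part of the staircase filled after $m$ steps. Then $\Gamma_m$ is the expectation of $x^{m-|J_m|}\prod_{j\in J_m}C_j$, which gives (i). Each step multiplies this product by $x$ or by some $C_j/C_{j-1}$. Comparing factors shows that $xC_{j-1}\leq C_j$ for all $j$, hence also $xC_j\leq(x^2+j^2)C_{j-1}$. This gives (ii).

For (iii), note that $C_j^{1/j}\leq C_{j+2}^{1/(j+2)}$, so it suffices to bound $C_j(k/10)^{1/j}$ for $j=k-1,k$. The reflection formula for the gamma function, and the inequality $\Gamma(t+\frac12)\leq\sqrt{2\pi}(t/e)^t$, give
$$C_j(x)\leq\frac{2^j}\pi\,\Gamma\Bigl(\frac{j+1}2\Bigr)^2\cosh\frac{\pi x}2\leq2\Bigl(\frac je\Bigr)^j\cosh\frac{\pi x}2.$$
It remains to use $e^{\pi/20-1}<0.4305$ and $k\geq26$.

For (iv), we have $c_j(0)=0$ for odd $j$ and $c_j(\pm1)=0$ for even $j$. So $\Phi(d,\theta)$ vanishes in $\theta$ to order at least $\frac{k^2-1}4>g+3$. Now use the first identity of Proposition \ref{ward}.
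\end{proof}

For an odd polynomial $P$, set
$$I(P):=\int_0^\infty\frac{P(x)\,dx}{e^{2\pi x}-1}.$$

\begin{lemma}\label{moment}
For $m\in\{2g-3,2g-1\}$ one has
$$\frac{m^2}{4\pi^2}-\frac92(g+1)\leq\frac{I(x^2\Gamma_m)}{I(\Gamma_m)}\leq\frac{(m+1)(m+2)}{4\pi^2}.$$
The upper bound holds for any odd $m$ and any non-zero odd polynomial of degree at most $m$ with non-negative coefficients.
\end{lemma}

\begin{proof}
The upper bound follows from $I(x^a)=a!\,\zeta(a+1)/(2\pi)^{a+1}$.

Write $m=2j+1$ and $\varsigma:=\frac32(g+1)$. By Lemma \ref{positive} (i) it suffices to treat $P=x\prod_{i=1}^j(x^2+\varsigma_i)$, where $\varsigma_i\geq0$ and
$$\sum_i\varsigma_i\leq\sum_{a\leq k}\frac{a^3-a}6=\frac{n(n-1)}6\leq j\varsigma.$$
By convexity $\sum_i(x^2+\varsigma_i)^{-1}\geq j(x^2+\varsigma)^{-1}$. So the ratio of $P/(e^{2\pi x}-1)$ to $(x^2+\varsigma)^je^{-2\pi x}$ is increasing, and it is enough to bound the normalized second moment of the latter density.

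Expanding the power, this moment equals $\mathbb E\bigl[y(y+1)\bigr]/4\pi^2$, where $y=m-2\ell$ and $\ell\in\{0,\ldots,j\}$ is distributed according to weights $\mu_\ell$ with
$$\frac{\mu_\ell}{\mu_{\ell-1}}=\frac{\pi^2\varsigma}{\ell(j+\frac12-\ell)}.$$
This recursion gives $\mathbb E[y(m-y)]\leq4\pi^2\varsigma$. For $y\geq\frac m2$ we have $y(y+1)+3y(m-y)\geq m^2+\frac m2$. The lower bound follows, provided the event $y<\frac m2$ has probability at most $\frac1{2m+1}$.

In this event $\ell>\frac m4>\frac j2$, and
$$\sum_{i\leq\ell}\log\bigl(i(j+\tfrac12-i)\bigr)\geq\int_0^\ell\log\bigl(t(j-t)\bigr)dt\geq\ell\log\frac{j^2}{e^2}.$$
The last inequality is an equality at $\ell=\frac j2$ and $\ell=j$, and follows in between by concavity. Since $\pi^2e^2\varsigma/j^2<0.96$ for $g\geq120$, we get $\mu_\ell\leq0.96^\ell\mu_0$. On the other hand $\mu_5\geq\frac{14^5}{5!}\mu_0>4000\mu_0$. The probability is thus at most $\frac{25}{4000}\,0.96^{m/4}$, which is less than $\frac1{2m+1}$ for $m\geq237$.
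\end{proof}

\section{The class of $\DD_g$ via test curves}

Let $t_1,t_3,\ldots$ and $u$ be variables. We write
$$f:=\sum_{j\ \mathrm{odd}}t_ju^j,\qquad w:=f',\qquad\mathsf c(f):=\frac12\coth\frac f2,$$
where primes denote derivatives in $u$. We expand $\mathsf c(f)$ as a Laurent series in $u$ with coefficients in $\mathbb Q[t_1^{\pm1},t_3,\ldots]$. For the series $A$ occurring below and a polynomial $\Psi$ in the $p_j$, we define $\langle A,\Psi\rangle$ as follows: put $u=1$, discard the monomials containing a negative power of $t_1$, replace $t_j$ by $\partial/\partial p_j$, apply the result to $\Psi$ and evaluate at the origin. Multiplication by $w,w',w''$ is adjoint to $D_1,D_2,D_3$ on series without negative powers of $t_1$, and $\langle e^{df+\theta w},\Psi\rangle=\Psi(d,\theta)$.

\begin{theorem}\label{formula}
Set $\gamma_g:=(-1)^g2^{k+2-2g}$. Then
$$\sigma_*\bigl(H^r\cap[\cB]^{\vir}\bigr)=\gamma_g\,\bigl\langle\mathsf c(f)\,w^{g-3}P,\ p_1^r\tau_k\bigr\rangle,$$
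where
$$P=\Bigl(\frac\lambda2-\frac\delta{12}\Bigr)w^4+\frac\kappa{24}\bigl(5w'^2-12ww'-3ww''\bigr)+\frac\delta{24}\bigl(6w^2+ww''-w'^2\bigr).$$
For $r>0$, the degree of $H^{r-1}$ on the general fibre of $\cB$ is $\gamma_g\langle\mathsf c(f)w^g,p_1^{r-1}\tau_k\rangle$.
\end{theorem}

\begin{proof}
\noindent{\bf (i)} We first recall the intersection theory of a fixed curve. For a family $V$ of rank two bundles on $Y$, write $4\ell^2:=-c_2(\mathcal{E}nd\,V)$ and $p_j(V):=-\wp_*(\ell^{j+1})/(j+1)$. Let $u^2$ be the restriction of $\ell^2$ to a point of $Y$.

Fix $o\in Y$, and let $\mathcal V$ be a universal bundle for the moduli space $M$ of stable bundles with determinant $\OO_Y(o)$. Write $c_2(\mathcal{E}nd\,\mathcal V)=2\alpha[o]-\beta+4\psi$ and $\psi^2=\gamma[o]$. Thaddeus \cite{Th} proved that for $a+2b+3c=3h-3$ and $e=a+c+1-h$,
$$\int_M\alpha^a\beta^b\gamma^c=(-1)^{h-c}\frac{h!\,a!}{(h-c)!\,e!}\,2^{2h-2-c}(2^e-2)\mathrm B_e.$$
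Here $\mathrm B_e$ is the Bernoulli number, and the integral is zero if $e<0$. We have $u^2=\beta/4$ and $\sum t_jp_j(\mathcal V)=\frac{\alpha f}{4u}-\frac{\gamma(uw-f)}{8u^3}$. Expanding $w^h$ binomially in $f/u$ and $w-f/u$, Thaddeus's formula takes the following form, cf. \cite{W}. For every even series $G$,
$$\int_MG(u)\,e^{\sum t_jp_j(\mathcal V)}=(-4)^{1-h}\Res_{u=0}\frac{G\,w^h\,du}{2u^{2h-2}\sinh(f/2)}.$$

The Hecke graph $\mathbf P=\mathbf P(\mathcal V_o)$ carries the elementary transformation $V$ of $\mathcal V$ at $o$, which is a family of semistable bundles with trivial determinant. If $\mathcal Q$ is the tautological quotient, we may take $u=c_1(\mathcal Q)-\frac12c_1(\mathcal V_o)$, and then $p_j(V)=p_j(\mathcal V)+\frac12u^j$. Each stable bundle with trivial determinant occurs along one rational curve in $\mathbf P$, its Hecke line, on which $-u$ has degree one. Pushing forward to $M$, we get
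\begin{equation}\label{even}
\int_{\mathbf P}(-u)\,G(u)\,e^{\sum t_jp_j(V)}=-(-4)^{1-h}\Res_{u=0}\ \mathsf c(f)\,G\,u^{2-2h}w^h\,du.
\end{equation}

For a family $\cE$ with a non-degenerate $\omega$-valued skew form, the locus $h^0\geq k$ is a Lagrangian degeneracy locus. Its class is the staircase $Q$-function of $c(-R\wp_*\cE)$, see \cite{Mu} and \cite{AF}. By \cite[III.8]{Mac} it equals $2^k\tau_k$, evaluated at $p_j(\cE):=-\frac{j!}2\mathrm{ch}_j(R\wp_*\cE)$. Here $p_1(\cE)=H$, and on a fixed smooth curve the two definitions of $p_j$ agree. The residue in (\ref{even}) serves only to select the part of the correct degree in the $t_j$. So (\ref{even}), applied in genus $g$, proves the last assertion of the theorem.

\vskip 3pt
\noindent{\bf (ii)} Let $T$ be one of the two test curves. We pass to a finite \'etale cover of $T$, and divide by its degree at the end. We can then twist $V$ to a family $F$ over $\mathbf P\times T$ with fibrewise determinant $\omega_Y(Z)$. Line bundles pulled back from the base are removed by twisting with a formal square root. The residue makes $\wp_*(F_{|Z})$ a symplectic bundle of rank $4$. Let $\mathbf G$ be its bundle of Lagrangian planes $\Lambda$. The sections of $F$ whose restriction to $Z$ lies in $\Lambda$ form a family $\cE$ over $\mathbf G$ of torsion-free sheaves on the curves $X_Z$, with a non-degenerate skew form.

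For a divisor $\Delta$ of large degree on $Y$, the space $H^0(E)$ is the intersection of two Lagrangians in $F(\Delta)/F(-Z-\Delta)$, namely $H^0(F(\Delta))$ and the preimage of $\Lambda$. So the locus $\{h^0(E)\geq k\}\subseteq\mathbf G$ carries a localized class mapping to $2^k\tau_k$. By Lemma \ref{gap}, both $F$ and $E$ are stable on this locus.

Conversely, if $E$ is a stable vector bundle on $X_Z$, then $\nu^*E$ is semistable, because $E$ has colength $2$ in it. So near $\cB^\circ$ the variety $\mathbf G$ is a fibration in Hecke lines over $\cN_T$. Cap the localized class with $-u$ and push it forward to $\mathcal P_T$. The result agrees with $[\cB_T]^{\vir}$ outside a set of dimension at most $r-1$, by Lemma \ref{boundary}. Since both classes have dimension $r$,
\begin{equation}\label{onT}
T\cdot\sigma_*\bigl(H^r\cap[\cB]^{\vir}\bigr)=2^k\int_{\mathbf G}(-u)\,(p_1^r\tau_k)(\cE).
\end{equation}

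\vskip 3pt
\noindent{\bf (iii)} By Grothendieck-Riemann-Roch,
$$p_j(\cE)=p_j(V)-\frac{Z^2}8\,ju^{j-1}[\mathrm{pt}]-\frac{j!}2\mathrm{ch}_j(\Lambda),$$
where $[\mathrm{pt}]$ is the point class of $T$. The Chern roots of $\wp_*(F_{|Z})$ are $\pm u_1,\pm u_2$, with $(u_1,u_2)=(u,\ell)$ for $T_0$ and $(u_1,u_2)=(\ell,\ell)$ for $T_1$. By localization on the Lagrangian Grassmannian, the push-forward of $\exp\bigl(-\frac12\sum t_j\,j!\,\mathrm{ch}_j\Lambda\bigr)$ is
$$G(u,\ell)=\frac1{2u_1u_2}\left(\frac{\sinh\frac12\bigl(f(u_1)+f(u_2)\bigr)}{u_1+u_2}-\frac{\sinh\frac12\bigl(f(u_1)-f(u_2)\bigr)}{u_1-u_2}\right).$$

Let $G_i(u)$ be the value of $\partial_\ell^iG$ at $\ell=u$. Integration over $T=Y$ takes $\ell^{j+1}$ to $-(j+1)p_j(V)$. Inserting $\int_TG$ in (\ref{even}) therefore amounts to differentiating the right-hand side in the direction $(f,w)\mapsto(f-\epsilon G_1,w-\epsilon G_2)$. We integrate by parts to remove the derivative of $\mathsf c$, and obtain
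$$\int_{\mathbf G}(-u)\,e^{\sum t_jp_j(\cE)}=-(-4)^{1-h}\Res_{u=0}\ \mathsf c(f)\,\Pi\,du,$$
$$\Pi=-\frac{Z^2}8u^{2-2h}w^{h+1}G_0-h\,u^{2-2h}w^{h-1}G_2+\bigl(u^{2-2h}w^{h-1}G_1\bigr)'.$$

At $u=1$, write $\Pi=\Pi_0+(e^f-1)\Pi_++(e^{-f}-1)\Pi_-$, with $\Pi_0$ and $\Pi_\pm$ polynomial in $w,w',w''$. The $\Pi_\pm$ involve only the monomials $w^a$ with $a\leq g$ and $w^aw'$ with $a\leq g-2$. Since $(e^{\pm f}-1)\mathsf c(f)=\pm\frac12(e^{\pm f}+1)$, Lemma \ref{positive} (iv) shows that these terms pair to zero with $p_1^r\tau_k$.

To find $\Pi_0$ we differentiate first, and then put $u=1$ and $e^f=1$. Set $A_1:=w'-3w$ and $A_2:=12w-5w'+w''$. The result is:
$$\begin{array}{c|cccc}
&-4G_0&-4G_1&-4G_1'&-4G_2\\ \hline
T_0&w&\frac12A_1&\frac12A_2&\frac72w-\frac32w'+\frac13w''+\frac1{12}w^3\\
T_1&w&A_1&A_2&A_2
\end{array}$$
Hence $-4\Pi_0/w^{h-2}$ equals
\begin{align*}
&\tfrac{h-3}6w^4+\tfrac{6-h}2w^2-h\,ww'+\tfrac{3-2h}6ww''+\tfrac{h-1}2w'^2&&\mbox{for }T_0,\\
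&(h-1)\bigl(w^4-6w^2-ww''+w'^2\bigr)&&\mbox{for }T_1.
\end{align*}
By (\ref{test}), these are the degrees of $P$ on $T_0$ and $T_1$. In view of (\ref{onT}), the theorem follows.
\end{proof}

\begin{remark}
The right-hand sides in Theorem \ref{formula} make sense in small genus as well. For $g=10$, $19$ and $20$ they give $\DD_g=7\lambda-\delta$, $845\lambda-132\delta$ and $2(146939\lambda-22946\delta)$, in agreement with \cite{FP} and \cite{F2}. We do not use these values.
\end{remark}

\section{The slope of $\DD_g$}

We separate the pole of $\mathsf c(f)=\frac1f+\sum_{a\ \mathrm{odd}}\mathrm B_{a+1}\frac{f^a}{(a+1)!}$ from its regular part. Let $\mathcal Z$ be the linear functional on odd polynomials in $d$ with $\mathcal Z(d^a)=\frac{\mathrm B_{a+1}}{a+1}$. Equivalently, $\mathcal Z(P)=2I\bigl(P(\mathrm ix)/\mathrm i\bigr)$. For homogeneous $\Psi$ with $\deg\Psi-m$ odd, we claim that
\begin{equation}\label{split}
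\bigl\langle\mathsf c(f)w^m,\Psi\bigr\rangle=\mathcal Z\bigl(\partial_\theta^m\Psi(d,0)\bigr)+\partial_\theta^m\Big|_{\theta=0}\int_{-\theta}^0\Psi(y,\theta)\,dy.
\end{equation}
The first term accounts for the regular part. For the second, write $\Psi=\sum_j\partial\widehat\Psi/\partial p_j$ with $\widehat\Psi$ divisible by $p_1$. Discarding negative powers of $t_1$ commutes with multiplication by $f$, up to terms independent of $t_1$, and these pair to zero with $\widehat\Psi$. Thus $\langle w^m/f,\Psi\rangle=\langle w^m,\widehat\Psi\rangle$. Since $\widehat\Psi(d,\theta)=\int_{-\theta}^d\Psi(y,\theta)dy$, this proves (\ref{split}).

Factors $w'$ and $w''$ do not involve $t_1$, so they can be replaced by applying $D_2$ and $D_3$ to $\Psi$. We call the two summands in (\ref{split}) the \emph{main term} and the \emph{polar term}. By (\ref{Gamma}), the main term of $(-1)^g\langle\mathsf c(f)w^{g+1},\Phi\rangle$ is
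$$A:=\frac{2\,N!}{(2g-3)!}\,I(\Gamma_{2g-3})\ \geq\ \frac{2\,N!}{(2\pi)^{2g-2}}.$$
We rescale $\DD_g$ by the positive constant $\eta_k/(|\gamma_g|A)$, and continue to write it as $a_g\lambda-b_g\delta$. Put
$$x_j:=\frac{I\bigl(x^{2-j}\,\Gamma_{2g-3+j}\bigr)}{(2g-1)(2g-2)\,I(\Gamma_{2g-3})}\qquad(j=0,1,2),$$
$$v_1:=\frac{2g-1}{g-1}(x_2-x_1),\qquad v_2:=\frac{2(2g-1)}g(x_1-x_0).$$
By Lemma \ref{positive} (ii), both $v_1$ and $v_2$ are non-negative.

\begin{proposition}\label{estimate}
There are numbers $0\leq v_0\leq1$ and $0\leq\mathfrak c\leq\frac k{(k-7)(g+1)}$ such that for $0\leq s\leq6$
$$a_g-s\,b_g=\frac{6-s}{12}+(12-s)\mathfrak a+s\,\mathfrak b+(7-s)\mathfrak c+\epsilon(s),$$
where $|\epsilon(s)|\leq130\,g^2(98/g)^g$ and
\begin{align*}
24\,\mathfrak a&=\frac{(6g-2)v_0}{(g-1)(g-2)}-\frac{(g+13)v_1+(g+3)v_2}{g-2},\\
24\,\mathfrak b&=-6x_2+\frac{(g-1)(3v_1+v_2)-2v_0}{g-2}.
\end{align*}
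\end{proposition}

\begin{proof}
By Proposition \ref{subsets}, the coefficient of $d^a\theta^b$ in $\tau_k$ has sign $(-1)^{(n-a-b)/2}$ or is zero. So no cancellation occurs when we multiply by $d+\theta$ or apply Leibniz's rule. In particular, $\eta_k(d+\theta)^r\partial_\theta^2\tau_k$ is dominated coefficient by coefficient by $\partial_\theta^2\Phi$, with the same signs. For $r>0$, the polynomial $\theta\Phi/(d+\theta)$ is dominated by $\Phi$ in the same way.

\vskip 3pt
\noindent{\bf (i)} We begin with the main terms. Write $[\Psi]:=(-1)^g\mathcal Z(\Psi(d,0))/A$. From (\ref{Gamma}) we have $[\partial_\theta^{g+1}\Phi]=1$ and
$$[\partial_\theta^{g-1}\Phi]=-x_2,\quad[d\,\partial_\theta^g\Phi]=-(2g-1)x_1,\quad[d^2\partial_\theta^{g+1}\Phi]=-(2g-1)(2g-2)x_0.$$
Set $v_0:=\bigl[\partial_\theta^{g-1}\bigl(\eta_k(d+\theta)^r\partial_\theta^2\tau_k\bigr)\bigr]$, which lies in $[0,1]$ by domination. Differentiating the identities of Proposition \ref{ward} at $\theta=0$, we find successively
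$$[\partial_\theta^{g-2}D_2\Phi]=-v_1,\qquad[d\,\partial_\theta^{g-1}D_2\Phi]=-(g-1)v_2,$$
$$[\partial_\theta^{g-2}D_3\Phi]=v_1+2v_2-\frac{2v_0}{g-1},$$
$$(g-2)[\partial_\theta^{g-3}D_2^2\Phi]=-(2g-1)v_1+(g-3)v_2+\frac{2v_0}{g-1}.$$
Substituting in Theorem \ref{formula}, the main term of $\sigma_*(H^r\cap[\cB]^{\vir})$ becomes $\frac\lambda2-\frac\delta{12}+\mathfrak a\kappa+\mathfrak b\delta$. The rest of $\DD_g$ is $\frac r{k-7}(7\lambda-\delta)$ times the fibre degree of $H^{r-1}$. Its main term is $\mathfrak c(7\lambda-\delta)$, where $\mathfrak c=\frac r{k-7}[\partial_\theta^g(\Phi/p_1)]$ if $r>0$, and $\mathfrak c=0$ otherwise. By domination the bracket lies between $0$ and $\frac1{g+1}$.

\vskip 3pt
\noindent{\bf (ii)} We turn to the polar terms. Let $|\Psi|_e$ be the sum of the absolute values of the coefficients of total degree $e$ in $\Psi(d,\theta)$. The polar term in (\ref{split}) is at most $m!\,|\Psi|_{m-1}$ in absolute value. Proposition \ref{ward} gives
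\begin{align*}
|D_2\Phi|_{g-3}&\leq5(g-1)|\Phi|_{g-2},\\
|D_3\Phi|_{g-3}&\leq2g(g-1)|\Phi|_g+3|D_2\Phi|_{g-3},\\
|D_2^2\Phi|_{g-4}&\leq5(g-2)|D_2\Phi|_{g-3}+|D_3\Phi|_{g-3}.
\end{align*}
Set $\Omega:=(g+1)!\,|\Phi|_g+(g-1)!\,|\Phi|_{g-2}$. The polar terms belonging to
$$w^{g+1},\quad w^{g-1},\quad w^{g-2}w',\quad w^{g-2}w'',\quad w^{g-3}w'^2$$
are bounded by $\Omega$, $\Omega$, $5\Omega$, $15\Omega$ and $26\Omega$ respectively. That of $r\langle\mathsf c(f)w^g,\Phi/p_1\rangle$ is bounded by $\Omega$. Adding up, $|\epsilon(s)|\leq130\,\Omega/A$.

We evaluate (\ref{Gamma}) at $x=k/10$ and $\theta=\mathrm ik/10$, where all monomials have the same phase. Lemma \ref{positive} (iii) gives $|\Phi|_e\leq(0.531k)^N(k/10)^{-e}$. Using $k^2<6g$ and $g!/(3g)!\leq(e^2/27g^2)^g$, we obtain
$$\frac\Omega A\leq\frac{(g+1)!}{(3g-2)!}\,(2\pi k)^{2g-2}\,0.531^{3g-2}\,10^g\leq g^2\Bigl(\frac{240\pi^2e^2\cdot0.531^3}{27g}\Bigr)^g\leq g^2\Bigl(\frac{98}g\Bigr)^g.\qedhere$$
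\end{proof}

Both theorems now follow.

\vskip 5pt
\noindent\emph{Proof of Theorem \ref{slopes}.}
The assertions about effectivity are Proposition \ref{psef}. In Proposition \ref{estimate} we substitute
$$x_2=x_0+\frac{g-1}{2g-1}v_1+\frac g{2(2g-1)}v_2.$$
For $0\leq s\leq6$ the resulting coefficients of $v_1$ and $v_2$ are negative, and that of $v_0$ is positive. Hence
$$a_g-s\,b_g\leq\frac{6-s}{12}-\frac s4x_0+\frac{(12-s)(6g-2)-2s(g-1)}{24(g-1)(g-2)}+\frac{(7-s)k}{(k-7)(g+1)}+|\epsilon(s)|.$$
For $g\geq120$, Lemma \ref{moment} gives $x_0\geq\frac1{4\pi^2}-\frac{1.2}g$. We also have $k\geq26$ and $|\epsilon(s)|<10^{-4}$. Taking $s=5.98$, we get
$$a_g-5.98\,b_g\leq\frac1{600}-1.495\Bigl(\frac1{4\pi^2}-\frac{1.2}g\Bigr)+\frac{1.04}g+\frac{1.4}g+10^{-4}<-0.036+\frac{4.24}g<0.$$
Since $\DD_g$ is pseudo-effective, $a_g\geq0$. Thus $b_g>0$ and $a_g/b_g<5.98$.

For the asymptotics, Lemma \ref{moment} shows that $x_0=\frac1{4\pi^2}+O(\frac1g)$. By Lemma \ref{positive} (ii) we have $x^2\Gamma_{2g-1}\leq(x^2+k^2)^2\,\Gamma_{2g-3}$. Applying both bounds of Lemma \ref{moment} and $k^2<6g$, we find
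$$\Bigl(\frac{g^2}{\pi^2}-O(g)\Bigr)I(\Gamma_{2g-1})\leq\Bigl(\frac{g^2}{\pi^2}+O(g)\Bigr)^2I(\Gamma_{2g-3}).$$
So $x_0\leq x_1\leq x_2\leq\frac1{4\pi^2}+O(\frac1g)$, and $v_1$ and $v_2$ are $O(\frac1g)$. Proposition \ref{estimate} then yields
$$a_g=\frac12+O\Bigl(\frac1g\Bigr),\qquad b_g=\frac1{12}+\frac1{16\pi^2}+O\Bigl(\frac1g\Bigr),$$
which gives the stated limit.\hfill$\Box$

\vskip 5pt
\noindent\emph{Proof of Theorem \ref{main}.}
By Theorem \ref{slopes} there is an effective divisor on $\mathcal M_g$ whose closure has class proportional to
$$E=a\lambda-\delta_0-\sum_{i\geq1}b_i\delta_i,\qquad a<5.98.$$
We have $b_1\geq12-a>1$ by \cite[Theorem 1.1]{FP}. For $i\geq2$ we have $b_i\geq0$, as one sees by moving the point of attachment on the genus $i$ component of a general curve in $\Delta_i$.

To control the higher boundary coefficients, we add a small multiple of a classical divisor. For odd $g$ we take the Hurwitz divisor of \cite{HM}, whose class is proportional to
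$$(g+3)\lambda-\frac{g+1}6\delta_0-\sum_{i\geq1}i(g-i)\delta_i.$$
For $g=2e-2$ we take the Petri divisor of \cite[Theorem 2]{EH}, whose class is proportional to
$$(6e^2+e-6)\lambda-e(e-1)\delta_0-(2e-3)(3e-2)\delta_1-3(e-2)(4e-3)\delta_2-\cdots,$$
the boundary coefficients increasing in absolute value. In both cases we obtain an effective class $E'=a'\lambda-\delta_0-\sum b_i'\delta_i$ with $a'\leq6+\frac{14}g<6.12$, with $b_1'\geq1$, and with $b_i'\geq10$ for $i\geq2$. In $\frac9{10}E+\frac1{10}E'$ every $-\delta_i$ has coefficient at least $1$, and $\lambda$ has coefficient less than $5.994$. Therefore $s(\mm_g)<6$.\hfill$\Box$

\end{document}
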